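\documentclass[11pt, reqno]{amsart}

\usepackage{amssymb,amsmath,amsfonts}
\usepackage{mathrsfs}

\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{result}[definition]{Result}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{example}[definition]{Example}

\newcommand{\eps}{\varepsilon}
\newcommand{\zt}{\zeta}
\newcommand{\tht}{\theta}
\newcommand{\bdy}{\partial}
\newcommand{\OM}{\Omega}
\newcommand{\D}{\mathbb{D}}
\newcommand{\smoo}{\mathcal{C}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\re}{{\sf Re}\,}
\newcommand{\im}{{\sf Im}\,}
\newcommand{\Cn}{\mathbb{C}^n}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pn}{\mathbb{P}^{n-1}}
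\newcommand{\br}{{\sf D}}
\newcommand{\Qh}{\widehat{Q}}
\newcommand{\Lev}{\mathscr{L}}
\newcommand{\En}{\mathscr{E}}
\newcommand{\con}{\mathscr{N}}
\newcommand{\nul}{{\sf Null}}

\begin{document}

\title[Complex geodesics, generic smoothness, etc.]{Complex geodesics, their generic smoothness, \\
and a superlinear boundary estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complex geodesic of a convex domain can fail to be smooth up to $\bdy\D$ even if the domain has
real-analytic boundary. We show that such geodesics are rare. Let $\OM\Subset\Cn$ be any convex domain with
real-analytic boundary or, more generally, a smoothly bounded convex domain having finite order of contact with
real lines. At each point of $\OM$, outside a closed set of directions of Hausdorff dimension less than $2n-2$,
the complex geodesics avoid all weakly pseudoconvex points and are as smooth as $\bdy\OM$. As a result, the
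Kobayashi metric and distance, the pluricomplex Green function and Lempert's circular representation are as
smooth as $\bdy\OM$ outside closed sets of measure zero. The proof rests on a superlinear estimate, valid for
all complex geodesics, which also shows that any two points of $\overline\OM$ lie on a unique complex
geodesic. Generic smoothness fails if $\OM$ is only assumed to be of finite D'Angelo type.
\end{abstract}
\maketitle

\section{Introduction}\label{S:intro}

Throughout, $\OM$ is a bounded convex domain in $\Cn$, $n\geq 2$, and $\D$ is the open unit disc. We write
$K_\OM$ and $\kappa_\OM$ for the Kobayashi distance and metric, normalized by $\kappa_\D(0;1)=1$. A
{\em complex geodesic} of $\OM$ is a holomorphic map $f:\D\to\OM$ that preserves Kobayashi distances. Our
subject is the smoothness of these maps up to $\bdy\D$, and of the invariant objects that are built from them.

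Let $I_z:=\{v\in\Cn:\kappa_\OM(z;v)<1\}$ be the indicatrix at $z\in\OM$. If $\OM$ is strictly convex (i.e.,
$\bdy\OM$ contains no segment), then for each $v\in\bdy I_z$ there is exactly one complex geodesic $f_{z,v}$
with $f_{z,v}(0)=z$ and $f_{z,v}'(0)=v$. The {\em circular representation} $\Phi_z:I_z\to\OM$ is given by
$\Phi_z(\zt v):=f_{z,v}(\zt)$. The pluricomplex Green function with pole $z$ is
$g_z=\log\tanh K_\OM(z,\cdot)$, so that $g_z\circ\Phi_z=\log\kappa_\OM(z;\cdot)$. The model for all regularity
theorems about these objects is the following. Here and below, $k$ stands for $\infty$ or $\omega$.

\begin{result}[Lempert, \cite{Le81, Le84}]\label{R:lempert}
Let $\OM$ be strongly convex, with $\smoo^k$-smooth boundary.
\begin{enumerate}
 \item[$a)$] The map $f_{z,v}(\zt)$ is of class $\smoo^k$ in $(z,v,\zt)$, up to $|\zt|=1$.
 \item[$b)$] $\Phi_z$ extends to a homeomorphism $\overline{I}_z\to\overline\OM$, which is a
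 $\smoo^k$-diffeomorphism off the origin.
 \item[$c)$] $\kappa_\OM$, $K_\OM$ and $g_z$ are of class $\smoo^k$ off the zero section, the diagonal and the
 pole, respectively.
\end{enumerate}
\end{result}

For weakly convex domains, attention has centred on {\em continuity} up to $\bdy\D$. Mercer \cite{Me} proved
H{\"o}lder continuity in $m$-convex domains. Bharali \cite{Bh} showed that continuity can fail in smoothly
bounded convex domains, but persists in some domains with infinitely flat boundary points. After the work of
Zimmer \cite{Zi}, Maitra \cite{Ma} and Nikolov--Sarkar \cite{NS}, Nikolov \cite{Ni} has recently proved
continuity in every $\C$-strictly convex domain. Much less is known about {\em smoothness}. To our knowledge,
beyond strongly (linearly) convex domains it has been understood only in explicitly solvable cases, such as
ellipsoids \cite{BFK, JPZ} and tubes \cite{Za, PZ}, and for small geodesics near a strongly pseudoconvex point
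(see \cite{BST}). The ellipsoids already show that Result~\ref{R:lempert} does not extend as it stands.

\begin{example}\label{Ex:egg}
A convex domain with real-analytic boundary, and a real hypersurface of directions at one of its points, for
which the complex geodesics are not Lipschitz.
\end{example}

\noindent Let $\OM=\{(z',z_n):\|z'\|^2+|z_n|^4<1\}$ and $0<b<1$. For each unit vector $e\in\C^{n-1}$,
\[
 f_e(\zt):=\left(\frac{(1-b^4)\zt}{1-b^4\zt}\,e,\ b\sqrt{\frac{1-\zt}{1-b^4\zt}}\,\right)
\]
is a complex geodesic through $(0,b)$; see \cite{JPZ}, or apply Result~\ref{R:dual} below with
$h=\big((1-b^4)(1-b^4\zt)\bar e,\,-2b^3(1-\zt)^{3/2}(1-b^4\zt)^{1/2}\big)$. Its direction at $(0,b)$ is
$[e:-b/2]$, and these directions form a sphere of dimension $2n-3$ in $\Pn$.\hfill$\blacktriangleleft$
\smallskip

The singularity of $f_e$ occurs where it touches the weakly pseudoconvex set $\{z_n=0\}$, which most geodesics
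of this domain never do. Bharali \cite[Section~1]{Bh} suggested that the boundary behaviour of {\em generic}
complex geodesics is governed by how much $\bdy\OM$ bends. We shall show that, in a large class of domains, the
generic geodesic misses the weakly pseudoconvex points altogether, and that Lempert's theory holds for it in
full.

\begin{definition}\label{D:type}
Let $\bdy\OM$ be $\smoo^\infty$-smooth. We say that $\OM$ has {\em finite real type} if there is an integer
$m\geq 2$ such that every real line has order of contact at most $m$ with $\bdy\OM$ at each point. A complex
geodesic $f$ of such a domain (it is continuous on $\overline\D$ by \cite{Me}) is called {\em regular} if
$\bdy\OM$ is strongly pseudoconvex at every point of $f(\bdy\D)$ and strongly convex at some point of
$f(\bdy\D)$. Otherwise, $f$ is called {\em exceptional}.
\end{definition}

This is the finite-type condition of Bruna--Nagel--Wainger \cite{BNW}. {\em Every bounded convex domain with
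real-analytic boundary has finite real type.} Indeed, a line with infinite order of contact would lie in
$\bdy\OM$, and compactness provides a uniform $m$.

Let $E_z\subset\Pn$ be the set of directions at $z$ of the exceptional geodesics through $z$. Let
$\Sigma_z\subset\overline\OM$ be the union of $\{z\}$ and the closures of the images of these geodesics. Our
main result is the following; $\dim_H$ denotes Hausdorff dimension.

\begin{theorem}\label{T:main}
Let $\OM$ be a bounded convex domain in $\Cn$ of finite real type, with $\smoo^k$-smooth boundary. There is an
$\eps>0$ such that the following hold for every $z\in\OM$.
\begin{enumerate}
 \item[$a)$] $E_z$ and $\Sigma_z$ are compact and nowhere dense in $\Pn$ and $\overline\OM$, respectively, and
 \[
  \dim_H E_z\leq 2n-2-\eps,\qquad \dim_H(\Sigma_z\cap\OM)\leq 2n-\eps.
 \]
 \item[$b)$] The pairs $(z,v)$ with $[v]\notin E_z$ form an open set, on which $f_{z,v}(\zt)$ is of class
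 $\smoo^k$ in $(z,v,\zt)$, up to $|\zt|=1$.
 \item[$c)$] $\Phi_z$ extends to a homeomorphism $\overline I_z\to\overline\OM$ whose inverse is a
 $\smoo^k$-diffeomorphism on $\overline\OM\setminus\Sigma_z$. In particular, $g_z$ is of class $\smoo^k$ on
 $\overline\OM\setminus\Sigma_z$.
 \item[$d)$] $\kappa_\OM$ and $K_\OM$ are of class $\smoo^k$ on open subsets of full Lebesgue measure in
 $\OM\times\Cn$ and $\OM\times\OM$, respectively.
\end{enumerate}
\end{theorem}

Thus the Kobayashi distance of any convex domain with real-analytic boundary is real-analytic off a closed null
set, and so is the solution $g_z$ of the homogeneous Monge--Amp{\`e}re equation. Our methods also give
information about {\em all} geodesics, exceptional or not.

\begin{theorem}\label{T:all}
Let $\OM$ be as in Theorem~\ref{T:main}, and let $m$ be as in Definition~\ref{D:type}.
\begin{enumerate}
 \item[$a)$] There is an $\eta>0$ such that every complex geodesic is H{\"o}lder continuous on $\overline\D$
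 with exponent $(1+\eta)/m$, and is of class $\smoo^k$ up to a dense open subset of $\bdy\D$.
 \item[$b)$] Any two distinct points of $\overline\OM$ lie on exactly one complex geodesic, up to
 automorphisms of $\D$.
\end{enumerate}
\end{theorem}

\begin{remark}
For strongly convex domains, part $(b)$ goes back to Lempert \cite{Le81} and Chang--Hu--Lee \cite{CHL}.
Arosio--Fiacchi \cite[Section~1]{AF} note that, for convex domains of finite type, it is not known whether an
interior point and a boundary point determine a unique geodesic. Part $(b)$ settles this for finite real type.
Strict convexity alone does not suffice for uniqueness \cite[Example~8]{Ni}.
\end{remark}

\begin{remark}
One cannot replace ``finite real type'' by ``finite D'Angelo type'' in Theorem~\ref{T:main}:
Example~\ref{Ex:tube} has a non-empty {\em open} set of non-Lipschitz geodesics. Example~\ref{Ex:egg} shows that
$E_z$ can have dimension $2n-3$. The $\eps$ that we obtain is small, and we do not know whether $\eps=1$ is
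always admissible.
\end{remark}

The weakly pseudoconvex points lie on countably many submanifolds of codimension at least two in $\bdy\OM$, so
one expects a generic curve to miss them. But geodesics depend only continuously on their data, a priori, so no
transversality theorem applies. We instead estimate the flux of geodesics past such a submanifold. The natural
bound for this flux is of order one, which is just not enough. The missing power comes from a superlinear
estimate, proved in Section~\ref{S:super}, which says that a geodesic lingers near each of its boundary values.
It refines the Hardy--Littlewood argument of \cite{Me, Bh}. Section~\ref{S:geom} contains the convex geometry
that we need. We prove Theorem~\ref{T:all} in Section~\ref{S:all}, estimate $E_z$ and $\Sigma_z$ in
Section~\ref{S:size}, and complete the proof of Theorem~\ref{T:main} in Section~\ref{S:main}.

\section{The geometry of the boundary}\label{S:geom}

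Until Example~\ref{Ex:tube}, $\OM$ is as in Theorem~\ref{T:main}, and $0\in\OM$. We write $u\cdot w:=\sum u_jw_j$.
For a real function $\rho$, we let $\bdy\rho$ be the vector $(\bdy\rho/\bdy z_j)_j$, so that
$d\rho(p)u=2\re(u\cdot\bdy\rho(p))$, and we let $\rho''(p)$ be the real Hessian. Also,
$d^c:=i(\overline\bdy-\bdy)$. In this section, the constants implied by $\lesssim$ and $\approx$ depend only on
$\OM$.

We first choose a defining function. Let $\mathfrak q$ be the Minkowski functional of $\OM$. Let $\rho+1$ be a
regularized maximum of $\mathfrak q^2$, $\frac12+a\|\cdot\|^2$ and $b\|\cdot\|^2-b'$. We choose the positive
constants so that $\rho+1$ equals the first function near $\bdy\OM$, the second near $0$, and the third outside
a compact set. Then $\rho$ is smooth and convex, $\OM=\{\rho<0\}$, and $\rho$ is of class $\smoo^k$ near
$\bdy\OM$. Along any line, and away from $0$, the second derivative of $\mathfrak q^2$ vanishes to order at most
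$m-2$, by homogeneity and Definition~\ref{D:type}. The form $\rho''$ dominates a convex combination of the
Hessians of the three functions. By compactness,
\begin{equation}\label{E:type}
 \sum_{j=2}^m|\bdy_e^j\rho(p)|\gtrsim 1\qquad\forall p\in\Cn,\ \forall e:\|e\|=1.
\end{equation}
Since $\mathfrak q$ is convex, we also have
\begin{equation}\label{E:normal}
 \rho''(p)(u,u)\geq\tfrac12\,(d\rho(p)u)^2\qquad\forall p\in\bdy\OM.
\end{equation}
Define
\[
 \br(p,q):=\rho(q)-\rho(p)-d\rho(p)(q-p),\quad Q_p(u):=\br(p,p+u),\quad
 \Qh_p(u):=\max_\tht Q_p(e^{i\tht}u).
\]
The functions $Q_p$ and $\Qh_p$ are convex and non-negative. The next lemma is a version of estimates in
\cite{BNW}.

\begin{lemma}\label{L:Q}
For all $p,q,w,u,u'\in\Cn$ and $s\in\R$:
\begin{enumerate}
 \item[$a)$] $\min(\|u\|^2,\|u\|^m)\lesssim Q_p(u)\lesssim\|u\|^2$ and $\rho''(p)(u,u)\lesssim Q_p(u)$;
 \item[$b)$] $Q_p(su)\lesssim\max(s^2,|s|^m)\,Q_p(u)$ and $Q_p(u+u')\lesssim Q_p(u)+Q_p(u')$;
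 \item[$c)$] $Q_q(u)+|(d\rho(q)-d\rho(p))u|\lesssim\br(p,q)+Q_p(u)$;
 \item[$d)$] $\br(q,w)\lesssim\br(p,q)+\br(p,w)$; in particular, $\br(q,p)\approx\br(p,q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a unit vector $e$, put $\gamma(s):=\rho''(p+se)(e,e)\geq0$. We claim that
\[
 Q_p(\pm te)=t^2\!\int_0^1\!(1-s)\,\gamma(\pm ts)\,ds\ \approx\ t^2\sum_{j=0}^{m-2}|\gamma^{(j)}(0)|\min(t,1)^j
 \qquad\forall t>0.
\]
For $t\leq1$, the sum is $\gtrsim t^{m-2}$ by \eqref{E:type}, while $\gamma(\pm ts)$ differs from its Taylor
polynomial of degree $m-2$ by $O(t^{m-1})$. As all norms on polynomials of degree at most $m-2$ are equivalent,
the claim holds for $t\leq t_0$, where $t_0>0$ is independent of $p$ and $e$. Hence the integral of $\gamma$
over any interval of length $t_0$ is bounded below. Since $\gamma$ is bounded, both sides are $\approx t^2$ for
$t\geq t_0$. The claim and convexity give $(a)$ and $(b)$. Next,
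\[
 Q_p(q-p\pm u)=\br(p,q)+Q_q(\pm u)\pm(d\rho(q)-d\rho(p))u,
\]
and the left-hand sides are $\lesssim\br(p,q)+Q_p(u)$. The sum of the two identities bounds $Q_q(u)$, and the
identities themselves bound the last term. This is $(c)$. For $(d)$, take $u=(w-p)-(q-p)$ in $(c)$ and use $(b)$.
\end{proof}

Let $\Lev$ be the positive measure on $\bdy\OM$ defined by the form $d^c\rho\wedge(dd^c\rho)^{n-1}$.

\begin{lemma}\label{L:levi}
For $p\in\bdy\OM$ and $0<\delta\leq1$, we have $\Lev\{q\in\bdy\OM:\Qh_p(q-p)\leq\delta\}\lesssim\delta^{n-1/2}$.
\end{lemma}
\begin{proof}
Let $B:=\{\Qh_p\leq\delta\}$, and let $u\in B$, $q\in p+B$. By Lemma~\ref{L:Q} and \eqref{E:normal},
\[
 \rho''(q)(u,u)\lesssim\delta,\qquad|d\rho(q)u|\lesssim|d\rho(p)u|+\delta\lesssim\delta^{1/2}.
\]
The set $B$ is a balanced convex body. By John's theorem, there are complex-linear coordinates in which it lies
between the balls of radii $1$ and $\sqrt n$. In these coordinates, $d^c\rho\wedge(dd^c\rho)^{n-1}$ has norm
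$\lesssim\delta^{n-1/2}$ on $p+B$. By convexity, the area of $\bdy\OM\cap(p+B)$ in these coordinates is at most
that of a sphere of radius $\sqrt n$.
\end{proof}

For $p\in\bdy\OM$, let $\nul_p$ be the null space of the semidefinite form $\rho''(p)$. By \eqref{E:normal},
$\nul_p\subset T_p(\bdy\OM)$. The point $p$ is strongly convex exactly when $\nul_p=\{0\}$. The Levi form equals
$\frac14[\rho''(p)(u,u)+\rho''(p)(iu,iu)]$, so $p$ is strongly pseudoconvex exactly when $\nul_p$ contains no
complex line. The following stratification is in the spirit of Catlin's weak regularity \cite{Ca}.

\begin{lemma}\label{L:strata}
There are connected $\smoo^k$-submanifolds $M_i\subset\bdy\OM$ and compact sets $Y_i\subset M_i$,
$i=1,2,\dots$, such that $\bdy\OM=\bigcup_iY_i$ and $T_pM_i\cap\nul_p=\{0\}$ for all $p\in M_i$. Moreover:
\begin{enumerate}
 \item[$a)$] there are constants $c_i>0$ such that $\br(p,q)\geq c_i\|p-q\|^2$ for $p,q\in Y_i$;
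 \item[$b)$] $\dim M_i\leq2n-2$ if $Y_i$ contains a point that is not strongly convex, and $\dim M_i\leq 2n-3$
 if $Y_i$ contains a point that is not strongly pseudoconvex.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $M\subset\bdy\OM$ be a $\smoo^k$-submanifold, and let $M'$ be the closed subset of $M$ on which
$\rho''|_{TM}$ is degenerate. We claim that $M'$ is covered by countably many $\smoo^k$-hypersurfaces of $M$.

Work in a chart of $M$, with coordinate fields $\bdy_j$. Let $J$ be a (possibly empty) set of indices, and let
$l\notin J$. Where the principal minor of $\rho''|_{TM}$ indexed by $J$ is non-zero, there is a unique field
$X=\bdy_l-\sum_{j\in J}a_j\bdy_j$ with $\rho''(X,\bdy_j)=0$ for all $j\in J$. Put $\beta:=\rho''(X,X)$. Given
$p\in M'$, choose $J$ so that this minor is non-zero at $p$ and $|J|$ is the rank at $p$. Then $\beta(p)=0$.

Let $\gamma$ be the integral curve of $X$ through $p$. Since $\rho''$ is bounded and semidefinite,
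$\|\frac{d}{dt}d\rho(\gamma(t))\|^2\lesssim\beta(\gamma(t))$. On the other hand,
\[
 (d\rho(q)-d\rho(p))(q-p)=\br(p,q)+\br(q,p)\gtrsim\|q-p\|^m\qquad\forall q\in\bdy\OM.
\]
So $\beta\circ\gamma$ cannot vanish to infinite order at $0$. Therefore $p$ lies on the hypersurface
$\{X^j\beta=0,\ X^{j+1}\beta\neq0\}$ for some $j\geq0$. The claim follows.

Start with $M=\bdy\OM$ and use descending induction on the dimension. The components of the sets
$M\setminus M'$ that arise are countably many and cover $\bdy\OM$. Write each as a countable union of compact
sets; this gives the pairs $(M_i,Y_i)$. Part $(a)$ follows from Taylor's formula when $p$ and $q$ are close, and
from Lemma~\ref{L:Q}$(a)$ otherwise. Part $(b)$ holds because $\dim M_i+\dim\nul_p\leq2n-1$ for $p\in M_i$.
\end{proof}

\section{A superlinear boundary estimate}\label{S:super}

The letter $\xi$ will always denote a point of $\bdy\D$, and $\sigma$ is normalized arc length on $\bdy\D$. In
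this section, the constants implied by $\lesssim$, or denoted by $C$, may depend on a compact subset of $\OM$
that contains the centres of the geodesics considered. Constants denoted by $C_0$ are at least $1$, may change
from line to line, and {\em depend only on $\OM$}.

\begin{result}[Lempert \cite{Le81}, Royden--Wong \cite{RW}; see {\cite[Chapter~11]{JP}}]\label{R:dual}
Let $G\subset\Cn$ be a bounded convex domain. There is a complex geodesic through any two points of $G$, and
through any point in any direction. A holomorphic map $f:\D\to G$ is a complex geodesic if and only if there is
an $h\in H^1(\D;\Cn)$ such that, for almost every $\xi$,
\[
 \re\big[(q-f(\xi))\cdot h(\xi)/\xi\big]<0\qquad\forall q\in G.
\]
\end{result}

We call $h$ a {\em dual map} of $f$. In our setting, the inequality means that $f(\xi)\in\bdy\OM$ and
\begin{equation}\label{E:dual}
 h(\xi)=\xi P(\xi)\,\bdy\rho(f(\xi)),\qquad P(\xi)>0.
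\end{equation}
If $g:\D\to\OM$ is holomorphic and $g(0)=f(0)$, then the mean value property gives
\begin{equation}\label{E:energy}
 \re\big[(f'(0)-g'(0))\cdot h(0)\big]=\frac12\int P\,\big[\br(f,g)-\rho(g)\big]\,d\sigma\ \geq\ 0 .
\end{equation}
Taking $g(\zt)=f(\lambda\zt)$, $|\lambda|\leq1$, we see that $f'(0)\cdot h(0)$ is positive. Unless we say
otherwise, we normalize it to be $1$. Note that \eqref{E:energy} implies the uniqueness of $f_{z,v}$. The next
lemma is essentially contained in \cite{Le81, Me}.

\begin{lemma}\label{L:holder}
The functions $f$, $h$ and $P$ have $\smoo^{0,1/m}$-norms $\lesssim1$, and $P\approx1$. The map
$(z,v)\mapsto f_{z,v}\in\smoo(\overline\D;\Cn)$ is continuous.
\end{lemma}
\begin{proof}
If the disc $w+\D u$ lies in $\OM$, then $\|u\|^m\lesssim Q_w(u)+Q_w(-u)\leq2|\rho(w)|$. By Graham's estimate
\cite{Gr}, $\kappa_\OM(w;u)$ is at least $\|u\|$ divided by twice the radius of the largest such disc in the
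direction $u$. The interior ball condition gives $K_\OM(f(0),w)\leq C-\frac12\log|\rho(w)|$, whence
$|\rho(f(\zt))|\lesssim1-|\zt|$. Thus $\|f'(\zt)\|\lesssim(1-|\zt|)^{1/m-1}$, and the Hardy--Littlewood lemma
gives the assertion on $f$. Continuity in $(z,v)$ follows from this and uniqueness.

The $H^1$ function $G:=(f-f(0))\cdot h/\zt$ satisfies $G(0)=1$. On $\bdy\D$ it equals $Pb$, where
$b:=(f-f(0))\cdot\bdy\rho(f)$ is of class $\smoo^{0,1/m}$ and $2\re b\geq|\rho(f(0))|$. So $\re G>0$ in $\D$, and
$\im\log G$ is the Poisson integral of $\arg b$. By Privalov's theorem, $\log G$ is bounded in
$\smoo^{0,1/m}$. The assertions on $P$ and $h$ follow.
\end{proof}

We now fix some notation. For $\xi\in\bdy\D$ and $0<r<1$, put
\[
 x:=|1-\xi|,\qquad t:=(1-r)/\sqrt r,\qquad\text{so that}\quad|\xi-r|^2=r(x^2+t^2).
\]
The map $r\mapsto t$ is a bijection onto $(0,\infty)$, and $t/2\leq1-r\leq t$ when $t\leq1$. The following
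identity is a form of the Julia--Wolff lemma.

\begin{lemma}\label{L:res}
Let $\varphi\in\hol(\D)\cap\smoo(\overline\D)$, and assume that $\psi(\xi):=\re[\varphi(\xi)/\xi]\geq0$. Then
\begin{equation}\label{E:res}
 \int\frac{\psi}{x^2+t^2}\,d\sigma=\frac{\re\varphi(r)}{1-r^2}-\re\varphi(0).
\end{equation}
If $\varphi(r)=o(1-r)$ as $r\to1$, then
\begin{equation}\label{E:tail}
 \int\frac{\psi}{x^2}\,d\sigma=-\re\varphi(0)\qquad\text{and}\qquad
 \int_{x\leq t}\frac{\psi}{x^2}\,d\sigma\leq\frac{2|\varphi(r)|}{1-r^2}.
\end{equation}
In particular, $\psi\equiv0$ if $\varphi(0)=0$ and either $\varphi(r)=0$ for some $r\in(0,1)$ or
$\varphi(r)=o(1-r)$.
\end{lemma}
\begin{proof}
The residue theorem, applied to $r\varphi(\zt)/[\zt(\zt-r)(1-r\zt)]$, gives \eqref{E:res}. Letting $t\to0$ gives
the equality in \eqref{E:tail}. Subtract \eqref{E:res} from it, and note that
$x^{-2}-(x^2+t^2)^{-1}\geq\frac12x^{-2}$ for $x\leq t$.
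\end{proof}

The point of the next result is that its exponent exceeds $1$.

\begin{proposition}\label{P:super}
There is an $\eta\in(0,1/m)$, depending only on $\OM$, such that the following hold for every complex geodesic
$f$, with dual map $h$.
\begin{enumerate}
 \item[$a)$] $\Qh_{f(\xi)}\big(f(\xi')-f(\xi)\big)\lesssim|\xi'-\xi|^{1+\eta}$ for all $\xi,\xi'\in\bdy\D$.
 \item[$b)$] If $g$ is a complex geodesic with $g(1)=f(1)$ (possibly $g=f$), then
 \[
  (g(r)-g(1))\cdot(h(r)-rh(1))=O\big((1-r)^{1+\eta}\big)\quad\text{as }r\to1.
 \]
\end{enumerate}
\end{proposition}
\begin{proof}
Put $p:=f(1)$, $F:=f-p$ and $\Delta(\xi):=\br(p,f(\xi))$. Let $\lambda$ be the measure
$x^{-2}\Delta\,d\sigma$ on $\bdy\D$.
\smallskip

\noindent{\bf Step 1.} {\em The mass of $\lambda$ is $\lesssim1$.} Apply \eqref{E:res} to
$\varphi=(f-f(r))\cdot h$. Here $2\psi\geq P\,\br(f,f(r))$, $\varphi(r)=0$ and $|\varphi(0)|\lesssim1$. Let $r\to1$,
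and use Fatou's lemma and Lemma~\ref{L:Q}$(d)$.

We may thus define
\[
 \delta(t):=t\int\min(x/t,\,t/x)^{1/m}\,d\lambda,
\]
and $\delta(t)=o(t)$ as $t\to0$, by dominated convergence. We claim that
\begin{equation}\label{E:holder}
 \int\Big(\frac{\Delta}{\delta}\Big)^{a}\frac{t}{x(x+t)}\,d\sigma\leq C_0\qquad\text{if }\delta\geq\delta(t)
 \text{ and }a\in\Big\{\frac1m,\ \frac12,\ 1-\frac1m\Big\}.
\end{equation}
Indeed, put $y:=x/t$ and $\omega:=y^{-1}\min(y,1/y)^{1/m}$, so that $\delta(t)=\int\Delta\,\omega\,d\sigma/x$. By
H{\"o}lder's inequality, the integral in \eqref{E:holder} is at most
\[
 \bigg(\int\Big[\frac{\omega^{-a}}{1+y}\Big]^{1/(1-a)}\frac{d\sigma}{x}\bigg)^{1-a}.
\]
The expression in square brackets is at most $y^{a(1-1/m)}$ for $y\leq1$, and at most $y^{-1/m^2}$ for
$y\geq1$. This proves \eqref{E:holder}.
\smallskip

\noindent{\bf Step 2.} {\em If $t\leq1$, $|1-\zt|\leq2t$ and $1-|\zt|\geq t/2$, then}
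\begin{equation}\label{E:F}
 \Qh_p(F(\zt))\leq C_0\,\delta(t),\qquad|F(\zt)\cdot\bdy\rho(p)|\lesssim t,\qquad\|F(\zt)\|\lesssim t^{1/m}.
\end{equation}
The last bound is part of Lemma~\ref{L:holder}. Let $L$ be a complex-linear functional. As $F$ is H{\"o}lder
continuous and $F(1)=0$, the Schwarz formula gives
\[
 L(F(\zt))=\int\Big[\frac{\xi+\zt}{\xi-\zt}-\frac{\xi+1}{\xi-1}\Big]\re L(F(\xi))\,d\sigma .
\]
The kernel has modulus at most $C_0\,t/[x(x+t)]$. For $L(u)=u\cdot\bdy\rho(p)$, we have $2\re L(F)=-\Delta$ on
$\bdy\D$, so Step~1 yields the second bound.

Now let $\delta=\delta(t)$, and let $L$ satisfy $\re L\leq1$ on the convex set $\{Q_p\leq\delta\}$. By
Lemma~\ref{L:Q}$(b)$,
\[
 |\re L(u)|\leq C_0\big[(Q_p(u)/\delta)^{1/m}+(Q_p(u)/\delta)^{1/2}\big]\qquad\forall u\in\Cn.
\]
Hence $|L(F(\zt))|\leq C_0$, by \eqref{E:holder}. By the bipolar theorem, $e^{i\tht}F(\zt)/C_0$ belongs to
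$\{Q_p\leq\delta\}$ for every $\tht$. This gives the first bound.
\smallskip

\noindent{\bf Step 3.} {\em Let $t\leq1$ and $\delta\geq\delta(t)$. If $\Qh_p(u)\leq C_0\delta$,
$|u\cdot\bdy\rho(p)|\lesssim t$ and $\|u\|\lesssim t^{1/m}$, then}
\begin{equation}\label{E:pair}
 |u\cdot(h(r)-rh(1))|\leq C_0P(1)\,\delta+C\,t^{1+1/m}.
\end{equation}
The number to be estimated is the Poisson integral, at $r$, of
\[
 \xi P(\xi)\;u\cdot\big[\bdy\rho(f(\xi))-\bdy\rho(p)\big]\ +\ \xi\,\big[P(\xi)-P(1)\big]\;u\cdot\bdy\rho(p).
\]
The second term contributes $O(t^{1+1/m})$, since $P\in\smoo^{0,1/m}$. For the first, apply
Lemma~\ref{L:Q}$(c)$ to $su$ and $isu$, with $s=\max(1,\Delta/\delta)^{1/m}$. This gives
\[
 \big|u\cdot[\bdy\rho(f(\xi))-\bdy\rho(p)]\big|\leq C_0\,\delta\,\big[1+(\Delta/\delta)^{1-1/m}\big].
\]
The Poisson kernel is at most $C_0\,t/[x(x+t)]$. So, by \eqref{E:holder}, the set on which $P\leq2P(1)$
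contributes at most $C_0P(1)\delta$. Elsewhere $x\gtrsim1$, so the Poisson kernel is $O(t)$ and the contribution
is $O(t\|u\|)$. This proves \eqref{E:pair}.
\smallskip

\noindent{\bf Step 4.} {\em We have $\delta(t)\lesssim t^{1+\eta}$.} Take $\varphi:=F\cdot(h-\zt h(1))$ in
Lemma~\ref{L:res}. By \eqref{E:dual},
\[
 2\psi=P\,\br(f,p)+P(1)\,\br(p,f)\geq P(1)\,\Delta .
\]
By Steps 2 and 3, $|\varphi(r)|\leq C_0P(1)\delta(t)+Ct^{1+1/m}=o(t)$. Now \eqref{E:tail}, together with Step~1
for $t\geq1$, gives
\begin{equation}\label{E:fill}
 \lambda\{x\leq t\}\leq C_0\int\min(x/t,\,t/x)^{1/m}\,d\lambda+C\min(t,1)^{1/m}\qquad\forall t>0.
\end{equation}
This inequality improves itself, as in the hole-filling technique of elliptic theory. Put $\eta:=1/(8mC_0)$, with
$C_0$ as in \eqref{E:fill}. For $0<a<1$, consider the bounded weight $w(t):=\max(t,a^2/t)^{-\eta}$. It satisfies
$w(t)\leq t^{-\eta}$ and
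\[
 \min(x/t,\,t/x)^{\eta}\leq w(t)/w(x)\leq\min(x/t,\,t/x)^{-\eta}.
\]
Integrate \eqref{E:fill} against $w(t)\,dt/t$ over $(0,\infty)$. By Tonelli's theorem,
\[
 \frac1\eta\int w(x)\,d\lambda\leq\frac{2C_0}{1/m-\eta}\int w(x)\,d\lambda+C
 \leq\frac1{2\eta}\int w(x)\,d\lambda+C,
\]
with $C$ independent of $a$. Letting $a\to0$, we get $\int x^{-\eta}d\lambda\lesssim1$. Hence
$\delta(t)\leq t\int(t/x)^\eta d\lambda\lesssim t^{1+\eta}$.
\smallskip

\noindent{\bf Step 5.} {\em Conclusion.} For $(b)$, apply \eqref{E:F} to $g$, and then \eqref{E:pair} with
$u=g(r)-p$ and $\delta=Ct^{1+\eta}$.

For $(a)$, we may assume that $\xi=1$ and $t:=|1-\xi'|\leq1$. Put $q:=f(\xi')$ and $w:=f(r\xi')$. Apply
\eqref{E:F} to $f$ and to $\zt\mapsto f(\xi'\zt)$. This shows that $\Qh_p(w-p)$ and $\Qh_q(w-q)$ are
$\lesssim t^{1+\eta}$. By parts $(d)$, $(c)$ and $(b)$ of Lemma~\ref{L:Q}, in this order, the same bound holds
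for $\br(q,p)$, for $\Qh_p(w-q)$, and for $\Qh_p(q-p)$.
\end{proof}

\section{The proof of Theorem~\ref{T:all}}\label{S:all}

As in \cite{Le81}, smoothness will come from the fact that $(f,h/\zt)$ maps $\bdy\D$ into the conormal bundle
\[
 \con:=\{(p,s\,\bdy\rho(p)):p\in\bdy\OM,\ s>0\}\subset\C^{2n}.
\]

\begin{result}[Chirka, \cite{Ch}; Schwarz reflection when $k=\omega$]\label{R:chirka}
Let a map be holomorphic on the inner side of an open arc of $\bdy\D$, and continuous up to this arc. If it
sends the arc into a totally real $\smoo^k$-submanifold, then it is of class $\smoo^k$ up to the arc.
\end{result}

If $(u,w)$ is tangent to $\con$ at $(p,s\,\bdy\rho(p))$, then
\begin{equation}\label{E:tangent}
 d\rho(p)u=0\qquad\text{and}\qquad2\re(u\cdot w)=s\,\rho''(p)(u,u).
\end{equation}
If $(iu,iw)$ is tangent too, then adding the two resulting identities shows that $\C u\subset\nul_p$. If,
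moreover, $u=0$, then $w$ and $iw$ are real multiples of $\bdy\rho(p)$, so $w=0$. Thus {\em $\con$ is totally
real over the strongly pseudoconvex points} (an observation of Webster \cite{We}), and {\em the part of $\con$
over each $M_i$ is totally real}.

\begin{proof}[The proof of Theorem~\ref{T:all}]
$(a)$ The H{\"o}lder estimate on $\bdy\D$, and hence on $\overline\D$, follows from
Proposition~\ref{P:super}$(a)$ and Lemma~\ref{L:Q}$(a)$. By Baire's theorem, every arc of $\bdy\D$ contains a
subarc that $f$ maps into a single $Y_i$. Result~\ref{R:chirka} applies to $(f,h/\zt)$ on this subarc.
\smallskip

$(b)$ Existence is known: see \cite{Me} or \cite[Corollary~5]{Ni}. Let $f$ and $g$ be geodesics through the two
points, and let $h$ and $\tilde h$ be any dual maps. We apply Lemma~\ref{L:res} to
$\varphi:=(f-g)\cdot(h-\tilde h)$, for which
\[
 2\psi=P\,\br(f,g)+\tilde P\,\br(g,f).
\]
It suffices to show that $\psi\equiv0$, after a suitable parametrization.

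If both points are in $\OM$, we may assume that $f$ and $g$ agree at $0$ and at some $r\in(0,1)$, and
Lemma~\ref{L:res} applies at once.

If exactly one point is in $\OM$, we may assume that $f$ and $g$ agree at $0$ and $1$. Rescale $\tilde h$ so that
$\tilde h(1)=h(1)$. Then $\varphi(r)$ is a sum of four terms of the kind in Proposition~\ref{P:super}$(b)$. So
$\varphi(r)=o(1-r)$, and $\psi\equiv0$.

If both points are in $\bdy\OM$, we may assume that $f$ and $g$ agree at $\pm1$. Let $\gamma$ be an automorphism
of $\D$ that fixes $\pm1$. Then $(\tilde h\circ\gamma)/\gamma'$ is a dual map of $g\circ\gamma$, and
$\gamma'(1)=1/\gamma'(-1)$ can be any positive number. After such a change and a rescaling,
$\tilde h(\pm1)=h(\pm1)$. Applying \eqref{E:tail} to $\varphi(\zt)$ and to $-\varphi(-\zt)$, we get
\[
 \int\frac{\psi}{|1-\xi|^2}\,d\sigma=-\re\varphi(0),\qquad\int\frac{\psi}{|1+\xi|^2}\,d\sigma=\re\varphi(0).
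\]
Hence $\psi\equiv0$ once more.
\end{proof}

\begin{remark}\label{R:homeo}
By Lemma~\ref{L:holder}, $\Phi_z$ extends continuously to $\overline I_z$. Its image is compact and contains
$\OM$. It is injective by the first two cases above. So $\Phi_z:\overline I_z\to\overline\OM$ is a
homeomorphism.
\end{remark}

\section{The size of the exceptional set}\label{S:size}

Fix $z\in\OM$; constants may now depend on $z$. Write $\kappa:=\kappa_\OM(z;\cdot)$, which is a norm, and
$S:=\bdy I_z$. For $v\in S$, let $f_v:=f_{z,v}$ and let $h_v$ be its dual map. Define
\[
 \En(v,v'):=\int\br(f_v,f_{v'})\,d\sigma,\qquad v,v'\in S.
\]
By Lemma~\ref{L:Q}$(d)$, $\En$ is symmetric and satisfies the triangle inequality, up to constant factors. It is
invariant under $(v,v')\mapsto(e^{i\tht}v,e^{i\tht}v')$. By \eqref{E:energy},
\begin{equation}\label{E:En}
 \En(v,v')\approx1-\re\big(v'\cdot h_v(0)\big).
\end{equation}
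In particular, $|v'\cdot h_v(0)|\leq\kappa(v')$ for all $v'\in\Cn$, with equality at $v'=v$. We also have
\begin{equation}\label{E:sup}
 \sup\nolimits_{\overline\D}\|f_v-f_{v'}\|\lesssim\En(v,v')^{1/(2m)}.
\end{equation}
Indeed, if the supremum is $s$, then $\|f_v-f_{v'}\|\geq s/2$ on an arc of length $\gtrsim s^m$, by
Lemma~\ref{L:holder}, and $\br(f_v,f_{v'})\gtrsim s^m$ on this arc.

We measure sets of directions by the Monge--Amp{\`e}re measure $\mu:=(dd^c\log\kappa)^{n-1}$ on $\Pn$, which is
defined in affine charts as in \cite{BT}. The measure on the left-hand side below is a multiple of Demailly's
pluriharmonic measure \cite{De}; compare \cite{BPT}. We shall not need this interpretation.

\begin{lemma}\label{L:flux}
For every Borel set $W\subset\bdy\OM$,
\[
 \int_{\Pn}\sigma\{\xi:f_v(\xi)\in W\}\,d\mu([v])\lesssim\Lev(W).
\]
\end{lemma}
\begin{proof}
Let $\rho_j:=\rho+\|\cdot\|^2/j$. For large $j$, the domains $\OM_j:=\{\rho_j<0\}$ are strongly convex, contain
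$z$, and increase to $\OM$. Define $\kappa_j$, $S_j$ and $\mu_j$ for $\OM_j$ as above. By Result~\ref{R:lempert},
the map $\Gamma_j:S_j\to\bdy\OM_j$ that sends $v$ to the value at $1$ of its geodesic is a diffeomorphism.

Let $f$ be the geodesic of $\OM_j$ given by $v\in S_j$. Let $h$ and $P$ be as in \eqref{E:dual}, with $\rho_j$ in
place of $\rho$. Let $u$ be the derivative of $f$ along a vector $\dot v$ tangent to $S_j$. Then $u(0)=0$, and the
holomorphic function $u\cdot h/\zt$ is purely imaginary on $\bdy\D$. So it is constant, and
$u(1)\cdot h(1)=\dot v\cdot h(0)$. As $h(0)=2\,\bdy\kappa_j(v)$, this says that
\[
 \alpha:=d^c\log\kappa_j\big|_{S_j}=\tfrac12P(1)\,\Gamma_j^*(d^c\rho_j).
\]
Therefore $\alpha\wedge(d\alpha)^{n-1}=(P(1)/2)^n\,\Gamma_j^*\big(d^c\rho_j\wedge(dd^c\rho_j)^{n-1}\big)$.

We next bound $P(1)$. The function $f'\cdot h$ is real on $\bdy\D$, so it is identically $1$. Thus $2/P(1)$ is
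the radial derivative of $\rho_j\circ f$ at $1$. The Poisson formula and convexity give
$\rho_j(f(r))\leq\frac{1-r}{1+r}\rho_j(z)$. Hence $P(1)\leq4/|\rho_j(z)|$, which is bounded independently of $j$
and $v$.

The form $\alpha\wedge(d\alpha)^{n-1}$ defines the measure obtained by integrating the angular measure on the
circles $\{e^{i\tht}v\}$ against $\mu_j$. For $v\in S$, let $f_{j,v}$ be the geodesic of $\OM_j$ with centre $z$
and derivative $v/\kappa_j(v)$. We have shown that, for continuous $\chi\geq0$ on $\Cn$,
\[
 \int_{\Pn}\!\int\chi(f_{j,v})\,d\sigma\,d\mu_j\lesssim\int_{\bdy\OM_j}\chi\,d^c\rho_j\wedge(dd^c\rho_j)^{n-1}.
\]
Let $j\to\infty$. The right-hand side tends to $\int\chi\,d\Lev$. The norms $\kappa_j$ converge to $\kappa$
uniformly on $S$, so $\mu_j\to\mu$ weakly \cite{BT}. By \eqref{E:energy},
$\int\|f_v-f_{j,v}\|^md\sigma\lesssim1-1/\kappa_j(v)$. So the inner integral converges uniformly in $v$ to the
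continuous function $\int\chi(f_v)\,d\sigma$. The lemma follows.
\end{proof}

For $v\in S$ and $0<\tau\leq1$, define the open set
\[
 U(v,\tau):=\big\{[v']\in\Pn:|v'\cdot h_v(0)|>e^{-\tau^2}\kappa(v')\big\}.
\]
By \eqref{E:En}, each point of $U(v,\tau)$ has a representative $v'\in S$ with $\En(v,v')\lesssim\tau^2$.

\begin{lemma}\label{L:lower}
We have $\mu(U(v,\tau))\gtrsim\tau^{2n-2}$.
\end{lemma}
\begin{proof}
In the chart $\{v':v'\cdot h_v(0)=1\}$, the set $U=U(v,\tau)$ is the bounded convex domain
$\{\log\kappa<\tau^2\}$. Since $\kappa$ is convex and $\kappa(v)=1$, we have $\log\kappa<\tau^2/2$ on
$U':=v+\frac13(\overline U-v)$.

Let $G$ be the pluricomplex Green function of $U$ with pole $v$. If $\ell$ is complex-affine, $\ell(v)=0$ and
$\re\ell<1$ on $U$, then $|\ell/(2-\ell)|\leq e^G$. Hence $|\ell|\leq1/3$ on $\{G\leq-\log7\}$, and so this set
lies in $U'$. Put
\[
 w:=\tau^2+\tfrac12\tau^2\max(G/\log7,\,-1).
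\]
Then $w=\log\kappa$ on $\bdy U$. The measure $(dd^cw)^{n-1}$ has mass $(\pi\tau^2/\log7)^{n-1}$. It is carried by
$\{G=-\log7\}$, where $w=\tau^2/2>\log\kappa$. By the comparison principle \cite{BT}, $\mu\{\log\kappa<w\}$ is at
least this mass.
\end{proof}

The measure $\mu$ may be very degenerate, so we must still relate $\En$ to the Euclidean distance.

\begin{lemma}\label{L:euclid}
Let $r_0,\beta\in(0,1)$. Then $S$ is a countable union of sets $A$, for each of which there is a constant $C_A$
with
\[
 \sup_{|\zt|\leq r_0}\|f_v(\zt)-f_{v'}(\zt)\|\leq C_A\,\En(v,v')^{\beta/2}\qquad\forall v,v'\in A.
\]
\end{lemma}
\begin{proof}
We may assume that $\beta\geq1/2$. Choose $a>0$ such that each set of $\sigma$-measure less than $a$ has harmonic
measure less than $1-\beta$ at all points with $|\zt|\leq r_0$. Let $\iota_v(\xi)$ be the least $i$ with
$f_v(\xi)\in Y_i$. There is a countable family of integer-valued step functions such that every $\iota_v$ agrees
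with one of them off a set of measure less than $a/2$. Let $A$ consist of the $v$ for which a given step function
serves.

Let $v,v'\in A$. Off a set of measure less than $a$, the points $f_v(\xi)$ and $f_{v'}(\xi)$ lie in the same
$Y_i$, with $i$ bounded in terms of $A$. Call this good set $T$. By Lemma~\ref{L:strata}$(a)$,
$\int_T\|f_v-f_{v'}\|^2d\sigma\leq C\,\En(v,v')$, where $C$ depends on $A$. Let $\omega$ be the harmonic measure
at $\zt$, where $|\zt|\leq r_0$. By subharmonicity and Jensen's inequality,
\[
 \log\|f_v(\zt)-f_{v'}(\zt)\|\leq\frac{\omega(T)}2\log\Big(\frac1{\omega(T)}\int_T\|f_v-f_{v'}\|^2d\omega\Big)
 +\log^+{\rm diam}(\OM).
\]
Since $\omega(T)\geq\beta$ and $\omega\leq\frac{1+r_0}{1-r_0}\sigma$, the estimate follows when $\En(v,v')$ is
small. It is trivial otherwise.
\end{proof}

\begin{proposition}\label{P:dim}
Let $\eps:=\eta/m$, where $\eta$ is as in Proposition~\ref{P:super}. Then $\dim_HE_z\leq2n-2-\eps$ and
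$\dim_H(\Sigma_z\cap\OM)\leq2n-\eps$.
\end{proposition}
\begin{proof}
By Lemma~\ref{L:strata}$(b)$, each $v\in S$ with $[v]\in E_z$ belongs to one of the following countably many
circle-invariant sets:
\begin{itemize}
 \item[(I)] $V=\{v:f_v(\bdy\D)\cap Y_i\neq\varnothing\}$, where $\dim M_i\leq2n-3$;
 \item[(II)] $V=\{v:\sigma\{f_v\in Y_i\}\geq1/l\}$, where $\dim M_i\leq2n-2$ and $l=1,2,\dots$
\end{itemize}
Fix one such $V$; constants may now depend on it. Put $d:=\dim M_i$.
\smallskip

\noindent{\bf Step 1.} {\em Let $s$ be small, and let $\mathscr U\subset\Pn$ be a Borel set. Assume that each of
its points has a representative $v'\in S$ such that $\sup\|f_{v'}-f_v\|\leq s$ for some $v\in V$. Then
$\mu(\mathscr U)\lesssim s^\eta$.}

Choose an $s$-net $\{p_\nu\}$ in $Y_i$ with $\lesssim s^{-d}$ points, and put
\[
 W:=\bigcup\nolimits_\nu\big\{q\in\bdy\OM:\Qh_{p_\nu}(q-p_\nu)\leq Cs^2\big\}.
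\]
By Lemma~\ref{L:levi}, $\Lev(W)\lesssim s^{2n-1-d}$.

In case (I), let $f_v(\xi_0)=p\in Y_i$ and $\|p-p_\nu\|\leq s$. If $|\xi-\xi_0|\leq s^{2/(1+\eta)}$, then
$\Qh_p(f_v(\xi)-p)\lesssim s^2$, by Proposition~\ref{P:super}$(a)$. By Lemma~\ref{L:Q}$(a)$--$(c)$, it follows
that $f_{v'}(\xi)\in W$, provided that $C$ is large. So $\sigma\{f_{v'}\in W\}\gtrsim s^{2/(1+\eta)}$, and
Lemma~\ref{L:flux} gives
\[
 \mu(\mathscr U)\lesssim s^{2-2/(1+\eta)}\leq s^\eta.
\]
In case (II), $f_{v'}(\xi)\in W$ whenever $f_v(\xi)\in Y_i$. So Lemma~\ref{L:flux} gives
$\mu(\mathscr U)\lesssim s$.
\smallskip

\noindent{\bf Step 2.} {\em For small $\tau$, the set $V$ is covered by $\lesssim\tau^{-(2n-1-\eps)}$ sets of
$\En$-diameter $\lesssim\tau^2$.}

Let $v_1,\dots,v_N\in V$ be such that the sets $U(v_j,\tau)$ are pairwise disjoint. By \eqref{E:sup}, Step~1
applies to their union with $s\approx\tau^{1/m}$. Together with Lemma~\ref{L:lower}, this gives
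$N\tau^{2n-2}\lesssim\tau^\eps$. Take a maximal such family. For each $v\in V$, the set $U(v,\tau)$ meets some
$U(v_j,\tau)$, so $\En(v,e^{i\tht}v_j)\lesssim\tau^2$ for some $\tht$. By \eqref{E:En},
$\En(e^{i\tht}v_j,e^{i\tht'}v_j)\lesssim|\tht-\tht'|^2$. It remains to divide each circle $\{e^{i\tht}v_j\}$ into
$\lesssim1/\tau$ arcs of angle at most $\tau$.
\smallskip

\noindent{\bf Step 3.} {\em Conclusion.} Fix $r_0$ and $\beta$, and let $A$ be one of the sets in
Lemma~\ref{L:euclid}. By the Cauchy estimates, $\|v-v'\|\leq C\,\En(v,v')^{\beta/2}$ on $A$. By Step~2,
$\dim_H(V\cap A)\leq(2n-1-\eps)/\beta$. Dividing $[0,r_0]$ into intervals of length at most $\tau$, we get in the
same way
\[
 \dim_H\{f_v(r):v\in V\cap A,\ 0\leq r\leq r_0\}\leq(2n-\eps)/\beta .
\]
Take the union over all $A$ and $V$, and let $\beta\to1$ and $r_0\to1$. This gives the bound for
$\Sigma_z\cap\OM$. It also shows that the preimage of $E_z$ in $S$ has dimension at most $2n-1-\eps$. This
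preimage is locally bi-Lipschitz equivalent to the product of $E_z$ and a circle, so its dimension is at least
$\dim_HE_z+1$.
\end{proof}

\section{The proof of Theorem~\ref{T:main}}\label{S:main}

It remains to study the regular geodesics. Let $\mathscr R$ be the set of pairs $(z,V)$, with
$V\in\Cn\setminus\{0\}$, such that $[V]\notin E_z$. It is open, by the last assertion of Lemma~\ref{L:holder},
because strong convexity and strong pseudoconvexity are open conditions. We follow Lempert's method of
linearization. Some care is needed, since $\bdy\OM$ need not be strongly linearly convex along $f(\bdy\D)$.

\begin{proposition}\label{P:regular}
On $\mathscr R$, the function $\kappa_\OM$ is of class $\smoo^k$. The map $f_{z,v}(\zt)$ is of class $\smoo^k$ for
$(z,v)\in\mathscr R$, $v\in\bdy I_z$ and $\zt\in\overline\D$. The differential of $\Phi_z$ is invertible at each
$V\in\overline I_z$ with $(z,V)\in\mathscr R$.
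\end{proposition}
\begin{proof}
Let $f$ be a regular geodesic, with $h$ and $P$ as in \eqref{E:dual}. As $\con$ is totally real over
$f(\bdy\D)$, Result~\ref{R:chirka} shows that $f$, $h$ and $P$ are of class $\smoo^k$ up to $\bdy\D$. Fix an
integer $l\geq1$. Consider the equations
\begin{equation}\label{E:system}
 \rho(f)=0,\qquad h/\xi-P\,\bdy\rho(f)=0\qquad\text{on }\bdy\D,
\end{equation}
where the unknowns $f,h$ are holomorphic and in $\smoo^{l,1/2}(\overline\D)$, and $P$ is real and in
$\smoo^{l,1/2}(\bdy\D)$. Near our solution, the left-hand sides define a $\smoo^k$-map between Banach spaces. For
any solution, $f'\cdot h$ is real on $\bdy\D$, so it is a real constant $s$. For ours, $s=1$.
\smallskip

\noindent{\bf Step 1.} {\em The linearization is Fredholm, of index $4n$.} After $P$ is eliminated, it is the
Riemann--Hilbert problem with the totally real boundary condition
\[
 L(\xi):=\big\{(u,\xi w):(u,w)\in T_{(f(\xi),\,h(\xi)/\xi)}\,\con\big\}\subset\C^{2n}.
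\]
Such a problem is Fredholm. Its index is $2n$ plus the winding number of the squared determinant of a real basis
of $L(\xi)$; see, e.g., \cite{Gl}. The real part of the form $w\cdot dp$ vanishes on $\con$. So the standard
complex symplectic form of $\C^{2n}$ takes values in $i\xi\,\R$ on $L(\xi)$. Its $n$-th power is a constant
multiple of the determinant, and the latter is non-zero on a basis of $L(\xi)$. Hence the winding number is $2n$.
\smallskip

\noindent{\bf Step 2.} {\em The differential of ${\sf ev}(f,h,P):=(f(0),sf'(0))$ is injective on the kernel of
the linearization.} Let $(u,w,\dot P)$ be in this kernel, and let $\dot s\in\R$ be the corresponding variation of
$s$. By \eqref{E:tangent},
\begin{equation}\label{E:jacobi}
 \re(u\cdot h/\xi)=0,\qquad2\re(u\cdot w/\xi)=P\,\rho''(f)(u,u)\geq0\qquad\text{on }\bdy\D.
\end{equation}
Since $f$ maps an arc of $\bdy\D$ into the strongly convex points,
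\begin{equation}\label{E:rigid}
 \re(u\cdot w/\xi)\equiv0\quad\Longrightarrow\quad u=0\text{ on an arc}\quad\Longrightarrow\quad u\equiv0.
\end{equation}
Suppose that $u(0)=0$ and $\dot sf'(0)+u'(0)=0$. By \eqref{E:jacobi}, $u\cdot h/\zt$ is an imaginary constant. Its
value at $0$ is $-\dot s$, so $\dot s=0$ and $u'(0)=0$. Then $u\cdot w/\zt$ is holomorphic and vanishes at $0$. By
the mean value property and \eqref{E:rigid}, $u\equiv0$. Now $w=(\dot P/P)h$ on $\bdy\D$, so
$\dot P/P=f'\cdot w=\dot s=0$. Hence $w=0$.
\smallskip

\noindent{\bf Step 3.} {\em Smoothness.} By Steps 1 and 2, the kernel has dimension exactly $4n$, and the
linearization is surjective. So the nearby solutions of \eqref{E:system} form a $\smoo^k$-manifold, on which
${\sf ev}$ is a local $\smoo^k$-diffeomorphism into $\C^{2n}$. These solutions have $P>0$ and
$f(\D)\subset\OM$, so they are complex geodesics, by Result~\ref{R:dual}. If ${\sf ev}(f,h,P)=(z,V)$, then
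$s=\kappa_\OM(z;V)$ and, by uniqueness, $f=f_{z,V/s}$. Hence $\kappa_\OM$ is of class $\smoo^k$ on $\mathscr R$, and
$(z,v)\mapsto f_{z,v}$ is a $\smoo^k$-map into $\smoo^{l,1/2}(\overline\D)$ for each $l$. This gives joint
smoothness up to $\bdy\D$. If $k=\omega$, then $f_{z,v}(e^{i\tht})=f_{z,e^{i\tht}v}(1)$ is jointly analytic in
$(z,v,\tht)$. Complexifying $\tht$ gives joint analyticity up to $\bdy\D$.
\smallskip

\noindent{\bf Step 4.} {\em The differential of $\Phi_z$.} Write $\Phi_z(rv)=f_{z,v}(r)$, where $0<r\leq1$ and
$v\in\bdy I_z$. A vector $(\dot r,\dot v)$ in the kernel of the differential gives a solution of the linearized
problem with
\[
 u(0)=0,\qquad u'(0)=\dot v,\qquad u(r)+\dot rf'(r)=0.
\]
As before, $u\cdot h=ic\zt$ with $c\in\R$. Pairing the last equation with $h(r)$ gives $icr+\dot r=0$. So
$\dot r=0$ and $u(r)=0$. If $r<1$, then $\varphi:=u\cdot w$ vanishes at $0$ and $r$. If $r=1$, then $w(1)$ is a
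real multiple of $h(1)$. Subtracting this multiple of $h$ from $w$ does not affect \eqref{E:jacobi}, and makes
$\varphi$ vanish to second order at $1$. In both cases, Lemma~\ref{L:res} and \eqref{E:rigid} give $u\equiv0$,
whence $\dot v=0$.
\end{proof}

\begin{proof}[The proof of Theorem~\ref{T:main}]
Since $\mathscr R$ is open, $E_z$ is compact. Proposition~\ref{P:dim} gives the bounds on the dimensions, with
$\eps$ independent of $z$. In particular, $E_z$ is nowhere dense. The set $\Sigma_z$ is the image, under the
homeomorphism of Remark~\ref{R:homeo}, of the part of the closed cone over $E_z$ that lies in $\overline I_z$. So
it is compact and nowhere dense too. This proves $(a)$.

Parts $(b)$ and $(c)$ follow from Proposition~\ref{P:regular}, Remark~\ref{R:homeo} and the formula
$g_z=\log\kappa_\OM(z;\Phi_z^{-1}(\cdot))$.

For $(d)$, note that $(z,V)\mapsto(z,\Phi_z(V))$ is an injective local $\smoo^k$-diffeomorphism on
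$\mathscr R\cap\{\kappa_\OM<1\}$. Its image $\{(z,w)\in\OM\times\OM:w\notin\Sigma_z\}$ is therefore open, and
$\tanh K_\OM(z,w)=\kappa_\OM(z;\Phi_z^{-1}(w))$ is of class $\smoo^k$ there. By $(a)$ and Fubini's theorem, this
image and $\mathscr R$ have full measure.
\end{proof}

We end by showing that the hypothesis on {\em real} lines cannot be traded for one on complex lines. We use the
form of the geodesics of tubes found by Zaj\k{a}c \cite{Za}. As in \cite[Example~1.2]{Bh}, we then pass to a
subdomain that contains them.

\begin{example}\label{Ex:tube}
A bounded convex domain $\OM\subset\C^2$ with $\smoo^\infty$-smooth boundary of finite D'Angelo type, and a
non-empty open set of points and directions, for each of which the complex geodesic is unique and is not
Lipschitz.
\end{example}

\noindent Let $B:=\{x\in\R^2:x_1^2+x_2^4<1\}$. For $\nu\in\R^2\setminus\{0\}$, let $X(\nu)$ be the point of
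$\bdy B$ with outer normal $\nu$. The map $X$ is locally H{\"o}lder continuous. Near the ray $\R_+(1,0)$, it
satisfies $X_2^3=X_1\nu_2/(2\nu_1)$.

Let $c=(a,b)\in\C^2\times\R^2$ range over a small neighbourhood of $c_0:=((1,-i),0)$ in the sphere
$\{\|c\|=\|c_0\|\}$. Put $h_c(\zt):=\frac12(a\zt^2+\bar a)+b\zt$. The curve $\nu_c(\xi):=h_c(\xi)/\xi$ lies in
$\R^2$ and is close to the unit circle, so it crosses the above ray transversally. For $y\in\R^2$ with
$\|y\|<1$, let $f_{c,y}$ be the holomorphic map with $\re f_{c,y}=X\circ\nu_c$ on $\bdy\D$ and
$\im f_{c,y}(0)=y$. It has a cube-root singularity at the crossing, so it is not Lipschitz. By Privalov's
theorem, there is an $R$ such that $\|\im f_{c,y}\|<R$ for all $c$ and $y$.

Let $\chi$ be a smooth, convex, non-decreasing function on $[0,\infty)$ that vanishes exactly on $[0,R^2]$. Put
\[
 \OM:=\{z\in\C^2:(\re z_1)^2+(\re z_2)^4+\chi(\|\im z\|^2)<1\}.
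\]
This domain is bounded and convex, with smooth boundary. Complex lines have order of contact at most $4$ with
$\bdy\OM$, so $\OM$ has finite D'Angelo type \cite{Mc}. By Result~\ref{R:dual}, $f:=f_{c,y}$ is a complex geodesic
of $\OM$, with dual map $h_c$. If $g:\D\to\OM$ has the same $1$-jet at $0$, then
$\int\re(f-g)\cdot\nu_c\,d\sigma=0$. As $B$ is strictly convex, $\re g=\re f$ on $\bdy\D$, so $g=f$.

The map $f$ determines $y$ and the direction of each $\nu_c(\xi)$. The components of $h_c$ are coprime
quadratic polynomials, so $f$ determines $c$ as well. Thus $(c,y,s)\mapsto(f_{c,y}(0),sf_{c,y}'(0))$, $s>0$, is a
continuous injection of an $8$-dimensional manifold into $\C^4$. By invariance of domain, its image is
open.\hfill$\blacktriangleleft$

\end{document}
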